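\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{sublemma}[lemma]{Sublemma}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[Positive entropy near elliptic points]{Positive Entropy for Almost Every Area-Preserving Map With an Elliptic Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large $r$ we prove that almost every area-preserving $C^r$ diffeomorphism of a closed surface that has a non-hyperbolic periodic point has positive metric entropy. Here ``almost every'' is meant in the sense of prevalence. The chaotic orbits are found in homoclinic tangles near the periodic point, whose return maps have logarithmic singularities.
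\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed oriented surface with an area form $m$, and let $\Diff^r_m(M)$ be the group of $C^r$ diffeomorphisms preserving $m$. For $f$ in this group the Lyapunov exponent
$$\lambda(z)=\lim_{n\to\infty}\frac1n\ln\|Df^n(z)\|$$
exists almost everywhere. By Pesin's formula, $f$ has positive metric entropy exactly when $\lambda>0$ on a set of positive area. We ask how often this happens.

The question arises for periodically forced differential equations. Forcing a homoclinic loop creates a tangle and horseshoes. Horseshoes have zero area, so one still has to decide whether the chaos can be observed. For a dissipative saddle, the singular limit of the return map is the circle map $x\mapsto x+a+L\ln|\Phi(x)|$, where $\Phi$ is the Melnikov function and $L$ is proportional to the forcing frequency. Takahasi and Wang \cite{TW} proved that this map is nonuniformly expanding for most $a$ when $L$ is large, as a step towards the two-dimensional return maps. For a Hamiltonian equation the return map is the \emph{separatrix map} \cite{ZF,Ch,PT}
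\begin{equation}\label{sep}
E'=E+\Phi(\theta),\qquad \theta'=\theta+a-L\ln|E'|\pmod 1 .
\end{equation}
It has the same logarithmic singularity, but it preserves area and has no one-dimensional limit. Its orbits wander in the stochastic layer $|E|=O(L)$, and most of this layer is only moderately unstable, however large $L$ is. Homoclinic tangles accumulate on a generic elliptic periodic point \cite{Z}. The \emph{positive entropy conjecture} asserts that a typical area-preserving map has positive metric entropy; see \cite[Conjecture 3.2]{B} and \cite[Question 0.1]{BT}.

Our main result proves the conjecture, in large finite smoothness, for maps with a non-hyperbolic periodic point. In Sect.~\ref{elem} we define a continuous map $\omega\mapsto g_\omega$ from the cube $[-1,1]^{\mathbb N}$, with its product Lebesgue probability, into any prescribed neighborhood of the identity in $\Diff^r_m(M)$. It does not depend on the map $F$ below.

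\begin{theorem}
There is $r_0$ such that the following holds for every integer $r\ge r_0$, every $F\in\Diff^r_m(M)$ and almost every $\omega$. If $P$ is a non-hyperbolic periodic point of $f=g_\omega\circ F$, then
$$m\{z\colon \dist(z,P)<\delta,\ \lambda(z)>0\}\ge\delta^{2r^2}$$
for all small $\delta>0$. In particular, $f$ has positive metric entropy unless all its periodic points are hyperbolic.
\end{theorem}

The perturbation is chosen once, and $f$ is then iterated deterministically. Since $F_1\circ g_\omega\circ F_2$ is conjugate to $g_\omega\circ F_2\circ F_1$, the maps with zero entropy and a non-hyperbolic periodic point form a Haar null set. That is, the complement is prevalent \cite{Chr,HSY}. Elliptic points persist under perturbation, so almost every map near the time-one map of the pendulum or of Duffing's equation (extended to a closed surface) has positive entropy. By Fubini's theorem, for any continuous family $(F_a)$ and almost every $\omega$, the conclusion holds for $g_\omega\circ F_a$ at Lebesgue almost every $a$.

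The theorem does not cover small $r$, the $C^\infty$ and analytic categories, or any individual map. It also leaves aside maps whose periodic points are all hyperbolic. When that property is robust, such maps are expected to be Anosov \cite{BT}.

Katok \cite{K} and Przytycki \cite{Pr} constructed non-Anosov examples with positive entropy. Berger and Turaev \cite{BT} proved that every smooth area-preserving map with a non-hyperbolic periodic point is a $C^\infty$ limit of maps with positive entropy, which settled a conjecture of Herman. Their maps have heteroclinic connections, which typical perturbations destroy. In the $C^1$ topology a generic map is Anosov or has zero entropy \cite{Bo}. Positive exponents for the standard map with a large parameter were obtained in \cite{BXY} with noise renewed at each step, and recently without noise in \cite{O,S}. Those arguments use strong expansion on nearly all of the phase space. Near an elliptic point the opposite holds, since invariant circles fill nearly all the area. Two arguments deal with this situation:

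\begin{itemize}
\item expansion gained near the singularity of (\ref{sep}) could be undone in the outer part of the layer, where no cone field is available. We show that this loss is sublinear in time. An orbit that undoes much expansion must return many times to each of its points. It then has a short description, and such orbits occupy little area;
\item $F$ is arbitrary and as rough as $g_\omega$, so its effect could add up coherently along a separatrix and make $\Phi$ degenerate. We use large-scale parameters to vary the speed along the separatrix. This produces square root cancellation, and small-scale parameters then control $\Phi'$.
\end{itemize}

Several ideas come from elsewhere. Following the growth lost when time is doubled is the method of \cite{O,S}, although we use none of their results. The exclusion in Sect.~\ref{exR} is an analogue of Wegner's estimate \cite{We}; compare \cite{SS}. Perturbing along an orbit to control recurrence goes back to \cite{KH}. We also use Yomdin's reparametrizations \cite{Y}, averaging as in \cite{N}, and H\"ormander's method for oscillatory integrals \cite{Ho}. The division into phase space analysis and parameter exclusion is that of \cite{TW}.

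In Sect.~\ref{phase} we state conditions (R) and (G1)--(G3) and show that they force positive exponents. In Sect.~\ref{measure} we show that they hold almost surely at all small scales. Two normal form computations are left to the Appendix.

\section{Phase space analysis}\label{phase}

Sect.~\ref{elem}--\ref{recover} concern arbitrary orbits. Sect.~\ref{setup}--\ref{global} concern a neighborhood of an elliptic point. Throughout, $r$ is large. Constants in $O(\cdot)$ and $\asymp$ may depend on $r$, $M$, $F$ and the order of a derivative. The letter $C$ in an exponent denotes an \emph{absolute} constant, independent of $r$, whose value may change. We write $X_\psi$ for the Hamiltonian vector field of $\psi$ and $\varphi_\psi^t$ for its flow.

\subsection{The perturbations and elementary facts}\label{elem}
Fix a Riemannian metric with area form $m$. For each $z$ fix a Darboux chart $\kappa_z$ centered at $z$, whose differential at the center is an isometry and whose derivatives of each order are bounded uniformly in $z$. For each $\rho=2^{-\nu}$, $\nu\ge\nu_0$, take a maximal $\rho/20$-separated subset of $M$. For $z$ in this subset we call $B=\kappa_z\{|u|<\rho\}$ a \emph{cell of radius} $\rho$, and $\kappa_z\{|u|<\rho/2\}$ its \emph{core}.

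Let $\chi$ be smooth, compactly supported in $|u|<1$, and equal to $1$ on $|u|\le3/4$. To each cell attach a parameter $\omega_B\in[-1,1]^{15}$, the polynomial $p_{\omega_B}$ of degree at most four with these coefficients, and the Hamiltonian
$$\psi_B(\kappa_z(\rho u))=\nu^{-2}\rho^{r+1}\chi(u)\,p_{\omega_B}(u).$$
Let $\phi_B$ be its time-one map, so that $\|\phi_B-\id\|_{C^j}=O(\nu^{-2}\rho^{r-j})$ for all $j$. The cells of one radius split into a bounded number of families of disjoint cells. We compose all the $\phi_B$, family by family, with larger cells acting first. Since $\sum\nu^{-2}<\infty$, the composition converges in $C^r$, uniformly in $\omega=(\omega_B)$. The limit is $g_\omega$. For large $\nu_0$ all partial products are as $C^r$-close to the identity as we wish.

Let $g_{\omega,\rho}$ be the product over the cells of radius at least $\rho$, and let $\psi_1$ be the sum of $\psi_B$ over the other cells. Then
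\begin{equation}\label{trunc}
\begin{gathered}
\|g_{\omega,\rho}\|_{C^j}=O(1+\rho^{r-j})\ \ (j\ge1),\qquad \|X_{\psi_1}\|_{C^j}=O(\rho^{r-j})\ \ (j\le r),\\
g_\omega\circ g_{\omega,\rho}^{-1}=\id+X_{\psi_1}+O(\rho^{2r-C})\ \text{ in }C^{30}.
\end{gathered}
\end{equation}

Put $f=g_\omega\circ F$ and $z_j=f^jz_0$, and define
$$\ell(a,b)=\ln\|Df^{b-a}(z_a)\|,\qquad \Delta(a,i,b)=\ell(a,i)+\ell(i,b)-\ell(a,b).$$
As $\det Df=1$, the function $\ell$ is symmetric and satisfies the triangle inequality. The quantity $\Delta$ is the expansion lost at time $i$. Until the end of Sect.~\ref{recover}, $Q$ is a large integer and all time intervals have length at most $Q$.

\begin{lemma}\label{tri}
Let $u_j=\ln|Df^j(z_0)v|$ with $v\ne0$. Then for $a\le b$,
$$|u_b-u_a|\le\ell(a,b)\le u_a+u_b-2\min_{[a,b]}u+3\ln Q.$$
\end{lemma}
\begin{proof}
In orthonormal frames whose first vector is parallel to $Df^jv$, the matrix of $Df(z_j)$ is triangular. Its diagonal is $e^{\pm(u_{j+1}-u_j)}$, and its corner entry $c_j$ has $|c_j|\le Q$. The product has diagonal $e^{\pm(u_b-u_a)}$ and corner entry $\sum_jc_je^{u_b-u_{j+1}}e^{u_a-u_j}$.
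\end{proof}

\subsection{Bounded distortion}\label{distortion}
A time interval is a \emph{$w$-block} if $\ell(i,j)\le w$ for all $i,j$ in it. In the next two lemmas $w\ge2\ln Q$ and $\eta=e^{-5w}$.

\begin{lemma}\label{dist}
Let $[0,n]$ be a $w$-block and $j\le n$. On $|x|\le3$ we have
$$\eta^{-1}\exp_{z_j}^{-1}f^j\exp_{z_0}(\eta x)=Df^j(z_0)T_j(x),$$
where $T_j(0)=0$ and $\|T_j-\id\|_{C^r}=O(Qe^{-2w})$. In particular, $\dist(f^jx,z_j)\le2e^w\dist(x,z_0)$ whenever $\dist(x,z_0)\le3\eta$.
\end{lemma}
\begin{proof}
Let $A_j=Df^j(z_0)$, so that $\|A_j^{\pm1}\|\le e^w$. The map
$$x\mapsto\eta^{-1}A_{j+1}^{-1}\exp_{z_{j+1}}^{-1}f\exp_{z_j}(\eta A_jx)$$
is tangent to the identity at $0$. On $|x|\le4$, its derivative of order $s\in[2,r]$ is $O(e^{(s+1)w}\eta^{s-1})=O(e^{-2w})$. The map $T_j$ is a composition of at most $Q$ such maps.
\end{proof}

\begin{lemma}\label{yom}
Let $0=t_0<\dots<t_N=n$ cut $[0,n]$ into $w$-blocks. Let $Y$ be the set of $x$ with $\dist(f^{t_j}x,z_{t_j})<\eta$ for all $j$. Then $\int_Y\|Df^n\|\,dm\le e^{2Nw/r}$.
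\end{lemma}
\begin{proof}
We follow \cite{Y} and work in the rescaled charts of Lemma \ref{dist}. Call a curve $\gamma\colon[0,1]\to\mathbb R^2$ \emph{tame} if it meets the unit disc and its derivatives of orders $1,\dots,r$ are at most $1$. Let $T$ be the map of one block. If $\gamma$ is tame, then $(T\gamma)^{(r)}=O(e^w)$.

Cut $[0,1]$ into $O(e^{w/r})$ intervals so that, after affine reparametrization by $[0,1]$, this derivative is at most $1$. On each of them $T\gamma$ is within $1$ in $C^r$ of its Taylor polynomial $\Pi$ of degree $r-1$. The set $\{|\Pi|\le2\}$ has at most $r$ components. After reparametrizing a component, all derivatives of $\Pi$ are $O(1)$, by Markov's inequality for polynomials. So the part of $T\gamma$ in the unit disc is covered by $O(e^{w/r})$ tame curves.

Repeat this for the $N$ blocks, starting from a chord of the unit disc. The image of the part of the chord in $Y$ has length at most $O(e^{w/r})^N$. Integrate over horizontal and vertical chords, and absorb the constants in $e^{Nw/r}$.
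\end{proof}

\subsection{Recovering expansion}\label{recover}
Our first condition says that an isolated point of an orbit prevents both close returns and loss of expansion.

\begin{itemize}
\item[(R)$_Q$] The following holds for $z_0$ outside a set of area $1/(2Q)$. If $0\le a<i\le b\le Q$, $0<s\le1/Q$, and $\dist(z_i,z_j)\ge s$ for all $j\in(a,b]\setminus\{i\}$, then
$$\dist(z_a,z_b)\ge s^{7r}\quad\text{and}\quad\Delta(a,i,b)\le7r\ln(1/s).$$
\end{itemize}

Set $k=\lceil3(\log_2r)^2\rceil$, $A=2^k$, $J=r^2$ and $\beta=1/(k+1)$. Note that $r\beta^2\to\infty$ as $r\to\infty$.

\begin{lemma}\label{loss}
If (R)$_Q$ holds, there is a set $Z_Q$ of area at most $1/Q$ with the following property. If $z_0\notin Z_Q$, $0\le a\le i\le b\le Q$, and $[a,b]$ is cut into $N$ $(\ln Q)$-blocks, then
$$\Delta(a,i,b)=O(N^{1-\beta}\ln Q).$$
\end{lemma}

\begin{proof}
Let $d_0$ be the least power of two exceeding $r\ln Q$. For a power of two $D\ge Ad_0$ put $w=5D/A$. An interval is a \emph{reversal of depth $D$} if it can be cut by $t_0<\dots<t_N$ into $N\le9kA$ $w$-blocks so that $\ell(t_0,t_N)\le w$ and $\ell(t_0,t_j)\ge D-w$ for some $j$.

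\begin{sublemma}\label{rev}
The set $Z_Q$ of points $z_0$ for which $[0,Q]$ contains a reversal has area at most $1/Q$.
\end{sublemma}

We first deduce the lemma. Let $z_0\notin Z_Q$. Take $u$ as in Lemma \ref{tri}, with the vector chosen so that $u_i-u_a=\ell(a,i)$, and extend $u$ piecewise linearly to $[a,b]$. A \emph{peak of height $D$} is an interval at whose endpoints $u$ takes the same value, inside which $u$ is larger, and on which $\osc u=D$. We claim:

\smallskip
\noindent$(*)$ \emph{a peak whose height is a power of two $D\ge Ad_0$ contains, for some $d\in\{D/2,D/4,\dots,D/A\}$, at least $2D/d$ non-overlapping peaks of height $d$.}
\smallskip

Suppose not, and normalize $u=0$ at the endpoints. Record the successive distinct points of $d\mathbb Z$ that $u$ visits. This is a walk with $N_d$ steps $\pm d$, and $N_D=2$. Its local maxima give non-overlapping peaks of height $d$. So it has fewer than $2D/d$ local maxima and fewer than $4D/d$ turns. Group its steps in pairs. Each pair is a turn or a step of the walk on $2d\mathbb Z$. Hence $dN_d\le2dN_{2d}+8D$, and $N_{D/A}\le9kA$.

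Round the times of the walk on $(D/A)\mathbb Z$ down to integers. Between consecutive times $\osc u\le2D/A+\ln Q$. By Lemma \ref{tri} these times define a reversal of depth $D$, a contradiction. This proves $(*)$.

A peak of height $D=2^j\ge d_0$ has in its interior at least $(D/Ad_0)^{1+1/k}$ of the points that cut $[a,b]$ into $(\ln Q)$-blocks. For $D\le Ad_0$ this holds because the peak does not fit in one block. For larger $D$ it follows by induction from $(*)$, as $2(d/D)^{1/k}\ge1$. So all peaks have height $O(N^{1-\beta}\ln Q)$.

Finally, $\Delta(a,i,b)\le2\ell(a,i)=2(u_i-u_a)$. Lemma \ref{tri} on $[i,b]$, together with $u_b-u_a\le\ell(a,b)$, gives
$$\Delta(a,i,b)\le2\bigl(u_i-\min_{[i,b]}u\bigr)+3\ln Q.$$
Thus $u$ drops by $(\Delta-3\ln Q)/2$ on both sides of $i$. If this number is positive, there is a peak of that height. The lemma follows.

\medskip
It remains to prove the sublemma. Consider a reversal of depth $D$ of an orbit outside the exceptional set of (R)$_Q$, and shift time so that it is $[0,n]$. Choose $b$ with $\ell(0,t_b)\ge D-w$. Let $a$ be the least index such that $\ell(0,t_j)\ge D/4+w$ for all $a\le j\le b$. Then
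\begin{equation}\label{arm}
\ell(t_a,t_b)\ge D/2,\qquad \Delta(0,t_j,n)\ge D/2\quad(a\le j\le b).
\end{equation}
Put $\eta=e^{-5w}$ and $\eta_1=e^{-3Jw}$.

\smallskip
\noindent\emph{Step 1 (Many returns):} We show that for $a\le j\le b$ there are at least $J$ times $t\in[0,n]$ with $\dist(z_t,z_{t_j})<\eta_1$. Suppose not, and let $s_0=\eta_1/J$, $s_{l+1}=s_l^{7r}$. Let $S$ be the set of times in $[0,n]$ whose points are joined to $z_{t_j}$ by chains of points of the segment with steps less than $s_0$. Then $\#S<J$.

If $t<t'$ are in $S$ and $\#(S\cap(t,t'])\le2^l$, then $\dist(z_t,z_{t'})\ge s_{l+1}$. For $l=0$, apply (R) to $(t,t']$ with $i=t'$ and $s=s_0$. For $l>0$, let $i$ be the median of $S\cap(t,t']$. By induction $z_i$ is at distance at least $s_l$ from the other points with times in $(t,t']$, so (R) applies with $s=s_l$.

Therefore $z_{t_j}$ is at distance at least $s_{l+1}$ from all other points of the segment, where $l=\lceil\log_2J\rceil$. By (R),
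$$\Delta(0,t_j,n)\le(7r)^{l+2}\cdot4Jw<D/2,$$
by the choice of $A$. This contradicts (\ref{arm}).

\smallskip
\noindent\emph{Step 2 (A short description):} Say that a block \emph{serves} $j$ if it contains a time $t$ with $\dist(z_t,z_{t_j})\le\eta/4$. We show that $N(2+\ln J)/J+2$ blocks suffice to serve all $j\in[a,b]$.

Call $j$ \emph{periodic} if two of the $J$ times of Step 1, say $t$ and $t+p$, lie in one block. Lemma \ref{dist} then gives $\dist(z_{t_j+i},z_{t+i})\le2e^w\eta_1$ for $0\le i\le p$. Hence $\dist(z_{t_j+p},z_{t_j})\le3e^w\eta_1$. Applying that lemma to the next $J$ blocks gives
$$\dist(z_{i+p},z_i)\le(2e^w)^J\,3e^w\eta_1\qquad(t_j\le i\le t_{\min(j+J,N)}).$$
Adding at most $Q$ such errors, we see that all these $z_i$ are within $\eta/4$ of $\{z_t,\dots,z_{t+p}\}$. So one block serves $J$ consecutive indices, and $N/J+1$ blocks serve all periodic $j$.

Every other $j$ is served by $J$ different blocks. Select each block independently with probability $(\ln J)/J$, and add one block for each $j$ that is missed. The expected total is at most $(N\ln J+N+1)/J$.

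\smallskip
\noindent\emph{Step 3 (Area):} Fix a partition of $M$ into at most $e^{15w}$ sets of diameter at most $e^{-7w}$. Record the times $t_j$, the indices $a,b$, the chosen blocks, the time serving each $j$, and the element of the partition containing the first point of each chosen block. Since $w\ge5r\ln Q$ and $J=r^2$, the number of records with a given $N$ is at most
$$Q^{5N}e^{15w(N(2+\ln J)/J+2)}\le e^{2Nw/r+30w}.$$
By Lemma \ref{dist}, two orbits with the same record are less than $\eta$ apart at the times $t_a,\dots,t_b$. By Lemma \ref{yom}, (\ref{arm}) and the invariance of area, their initial points fill an area at most $e^{-D/2+2Nw/r}$. As $Nw\le45kD$ and $k/r$ is small, all records together give area at most $e^{-D/4}$. Hence
$$m(Z_Q)\le1/(2Q)+(Q+1)\sum_De^{-D/4}\le1/Q.\qedhere$$
\end{proof}

\subsection{Initial setup}\label{setup}
A periodic point is \emph{nondegenerate elliptic} if its multipliers have modulus one and are not roots of unity of order at most $r$, and its first Birkhoff coefficient is nonzero. It is \emph{$n_*$-regular} if its period is at most $n_*$ and three quantities are at least $1/n_*$: the distance of the multipliers from these roots, the modulus of the Birkhoff coefficient, and the separation of the points of the orbit.

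\smallskip
\noindent\emph{Standing assumption for the rest of this section: $\delta$ is a small power of two, and $P$ is an $n_*$-regular point of $g_{\omega,\delta}\circ F$, of period $n$.}
\smallskip

Constants in $O(\cdot)$ may now depend on $n_*$. We write $X\lesssim Y$ if $|X|\le\delta^{-C}Y$ for all small $\delta$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. This notation absorbs multiplicative constants and powers of $\ln\delta$.

By Birkhoff's normal form there is a Darboux chart centered at $P$, with derivatives of each order $O(1)$, in which $(g_{\omega,\delta}\circ F)^n$ agrees to order $r-1$ with a twist map. That map rotates the circle enclosing area $I$ by $\alpha(I)$ turns, where $\alpha$ is a polynomial with $|\alpha'(0)|\asymp1$. Choose a prime $q\asymp\delta^{-2}$, an integer $p$ and $I_0\in[\delta^2,2\delta^2]$ with $\alpha(I_0)=p/q$. As coordinates take the angle $x\in\mathbb R/\mathbb Z$ and $y=\pm(I-I_0)/\delta^2\in[-\frac12,\frac12]$. The twist map becomes $R\circ\varphi_h^{1/q}$, where
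$$R(x,y)=(x+p/q,y),\qquad h=h(y),\quad h(0)=h'(0)=0,\quad h''\asymp1.$$
The sign of $y$ is chosen so that $h''>0$. We orient $M$ so that $m=\delta^2dx\wedge dy$.

Next we split $f$ into a smooth part and a fine part. Let $\sigma\le\delta^3$ be a power of two and put $\rho=\delta\sigma$. Near each point of the orbit of $P$, write $F$ in terms of a generating function of class $C^{r+1}$. Convolve this function at scale $\rho$ with a kernel whose moments of orders $1,\dots,r$ vanish. We obtain an area-preserving $\tilde F$ with $\|\tilde F\|_{C^j}=O(1+\rho^{r-j})$ for all $j$, and $\|\tilde F-F\|_{C^j}=O(\rho^{r-j})$ for $j\le r$. Let $\psi_2$ be the generating function of $\tilde F^{-1}\circ F$, and put $\tilde f=g_{\omega,\rho}\circ\tilde F$. By (\ref{trunc}), near $P$,
\begin{equation}\label{split}
\begin{gathered}
f^n\circ\tilde f^{-n}=\id+X_\psi+O(\rho^{2r-C})\ \text{ in }C^{30},\\
\psi=\sum_{j=0}^{n-1}\psi_1\circ\tilde f^{-j}+\sum_{j=1}^{n}\psi_2\circ\tilde f^{-j},\qquad \|X_\psi\|_{C^j}=O(\rho^{r-j})\quad(j\le r/2).
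\end{gathered}
\end{equation}

Fix a power of two $\rho_1\asymp\delta^3$ so small that cells of this radius meeting the circle $y=0$ have $x$-diameter less than $1/(4q)$. Let $\mathcal B$ be the set of cells of radius $\rho_1$ or $\rho_1/32$ that meet this circle. Denote their $O(\delta^{-2})$ scalar parameters by $\omega_s$. If $\omega_s$ belongs to $B$, put
$$V_s(x)=\delta^{-2}\sum_{j=0}^{q-1}\frac{\partial\psi_B}{\partial\omega_s}(x+j/q,0).$$

The next lemma, proved in the Appendix, says that near the resonance the smooth part is a pendulum. \emph{Scaled derivatives} are derivatives of positive order with respect to $(x/\sigma,v)$.

\begin{lemma}\label{nf}
There is a $1/q$-periodic function $V_0$, determined by the parameters of the cells of radius at least $\delta^4$ outside $\mathcal B$, such that $V=V_0+\sum_s\omega_sV_s$ satisfies $\|V'\|_{C^{30}}\lesssim\delta^{3r}$ and the following holds.

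Suppose $\osc V\asymp\tau^2$ with $\tau^2\approx\delta^{3r}$, and let $\sigma$ be the power of two nearest to $\tau^{1-1/r^2}$. On any strip $|v|\le O(1)$ there are an embedding $\Theta\colon(x,v)\mapsto(x,y)$ and a function $H(x,v)$ of period $1/q$ in $x$, both determined by $\tau$ and $\tilde f$, such that:
\begin{itemize}
\item[(a)] $\Theta^*(dx\wedge dy)=\tau\,dx\wedge dv$, $\|\Theta-(x,\tau v)\|_{C^{30}}\lesssim\delta^r$, and $\|\Theta^{-1}\|_{C^{30}}\le\tau^{-C}$;
\item[(b)] $\Theta^{-1}\circ\tilde f^n\circ\Theta=R\circ\varphi_H^{\tau/q}+O(\tau^{9r})$ in $C^{30}$;
\item[(c)] $\|\nabla(H-\frac12h''(0)v^2-\tau^{-2}V)\|_{C^{30}}\lesssim\delta^r$;
\item[(d)] all scaled derivatives of $\Theta/\sigma$ are $O(1)$, and those of $D^2H$ are $\lesssim1$;
\item[(e)] the bound (c) survives up to three differentiations in any $\omega_s$, and these derivatives of $\Theta$ and $\tilde f$ are $\lesssim\tau^2$ in $C^1$.
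\end{itemize}
\end{lemma}

We require that $V$ have a nondegenerate maximum. The absolute exponents hidden in (G1) and (G2) below are those that Sect.~\ref{measure} provides.

\begin{itemize}
\item[(G1)] For some $x_0$ and all $x$, \ $V(x_0)-V(x)\gtrsim\delta^{3r}\dist(x-x_0,q^{-1}\mathbb Z)^2$.
\end{itemize}

Under (G1) we have $\osc V\approx\delta^{3r}$. Let $\tau$ be the power of two with $\tau^2\le\osc V<4\tau^2$. Since $\tau\approx\delta^{3r/2}$ and $r\beta^2$ is large,
\begin{equation}\label{hier}
\tau^{-\beta^2/100}\gg\delta^{-C}
\end{equation}
for each of the finitely many absolute constants $C$ that we meet.

\subsection{The separatrix map}\label{sepmap}
Assume (G1). By Lemma \ref{nf}(c), $H$ has $q$ saddles near the points $(x_0+j/q,0)$, all on one level, which we normalize to be $H=0$. This level consists of $q$ upper and $q$ lower \emph{edges}. They are graphs over the $x$-axis, and they enclose $q$ \emph{eyes} in which $H<0$. On an edge $|dv/dx|\lesssim1$. Parametrize each edge $c$ by a solution $\gamma_c(t)$ of the Hamiltonian $\tau H$. Put
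$$\hat\psi=\delta^{-2}\psi\circ\Theta,\qquad \mu_1=\delta^r\tau^{r+1},\qquad\mu=\tau^{-5/2}\mu_1 .$$
Since $(\sigma/\tau)^{r+1}\lesssim1$, (\ref{split}) and Lemma \ref{nf}(d) give:
\begin{equation}\label{fine}
\text{the scaled derivatives of $\hat\psi$ of orders up to $r/2$ are }\lesssim\mu_1.
\end{equation}

In the coordinates $(x,v)$ we have $f^n=G\circ R\circ\varphi_H^{\tau/q}$, where $G$ is exact and $G=\id+\tau^{-1}X_{\hat\psi}+O(\tau^{2r-C})$ in $C^{20}$. Hence $f^{nq}$ is the time-one map of a Hamiltonian
$$\tau H(x,v)+\mathcal R(x,v,t),\qquad\|\mathcal R\|_{C^{15}}\le\tau^{-C}\mu,$$
of period one in $t$. One obtains it by switching on the generating function of $f^{nq}\circ\varphi_H^{-\tau}$ smoothly in time. The total first-order change of $H/\mu$ along the edge $c$ is the \emph{Melnikov function}
\begin{equation}\label{mel}
\Phi_c(\theta)=-\frac1{\mu\tau^2}\sum_{j\in\mathbb Z}\frac{d}{dt}\hat\psi\bigl(R^j\gamma_c(t)\bigr)\Big|_{t=j/q-\theta}.
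\end{equation}
It has period one. Changing the origin of time on $c$ only translates it.

\begin{itemize}
\item[(G2)] $\|\Phi_c\|_{C^8}\lesssim1$ for every edge $c$.
\end{itemize}

The following lemma is proved in the Appendix.

\begin{lemma}\label{return}
Assume (G1) and (G2). There are a number $L\approx1/\tau$ and a small box around each saddle with the following properties. Let $\Sigma_c$ be the side through which the edge $c$ leaves its box, with $\gamma_c(0)\in\Sigma_c$ and coordinates $\theta=t\bmod1$ and $E=H/\mu$, $|E|\le\tau^{-2}$.
\begin{itemize}
\item[(a)] The flux form on $\Sigma_c$ is $(1+o(1))\tau\mu\,d\theta\,dE$. An orbit starting on $\Sigma_c$ reaches the next box in time $\lesssim L$.
\item[(b)] If $|E+\Phi_c(\theta)|\ge\tau^2$, then $E$ changes by $O(\tau^{10})$ inside that box. The orbit leaves it through $\Sigma_{c'}$, where $c'$ is the edge that follows $c$ along the level curves of $H$ with the sign of $E+\Phi_c(\theta)$. The total time is at least $2L$ and is $\lesssim L$.
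\item[(c)] Up to $O(\tau^{10})$ in $C^8$, this map $\Sigma_c\to\Sigma_{c'}$ is (\ref{sep}), with $\Phi=\Phi_c$ and some $a=a_c$.
\end{itemize}
\end{lemma}

Put $K=L^{\beta/8}$. The last condition says that $\Phi_c$ is rarely flat.

\begin{itemize}
\item[(G3)] For every edge $c$, the set $\{\theta\colon|\Phi_c'(\theta)|<K^{-1/2}\}$ has length at most $K^{-2/5}$.
\end{itemize}

\subsection{Global dynamical properties}\label{global}

\begin{lemma}\label{chaos}
Assume (G1)--(G3), and (R)$_Q$ for all $Q\ge1/\delta$. Then the points within distance $O(\delta)$ of $P$ at which $\lambda>0$ fill an area at least $\delta^{7r^2/4}$.
\end{lemma}

\begin{proof}
In this proof time is counted in iterates of $f^{nq}$, also in $\ell$ and $\Delta$. Put $m_0=\delta^2\tau\mu L$.

\smallskip
\noindent\emph{Step 1 (An invariant layer):} We use Moser's twist theorem \cite{Mo} in the finitely differentiable form of \cite{Ru}. It gives $\epsilon_0>0$ with this property. Suppose a map of $(\mathbb R/\mathbb Z)\times[-2,2]$ is $\epsilon_0$-close in $C^8$ to some map $(\theta+a\pm y,y)$, and every essential curve meets its image. Then the map has an invariant graph in $|y|\le1$.

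The nearby level curves of $H$ follow $q+2$ cycles of edges: the upper edges, the lower edges, and the boundary of each eye. Consider the return map along a cycle of $l\le q$ edges. Write $E=\pm LK+Ky/l$, with the minus sign for an eye. By Lemma \ref{return} and (G2), this map differs from a map $(\theta+a\mp y,y)$ by $\lesssim1/K$ in $C^8$. This is small by (\ref{hier}). An essential curve and its image have the same Poincar\'e--Cartan integral. By Stokes' theorem they cannot bound an annulus of nonzero flux, so they meet.

We thus obtain $q+2$ invariant tori of the flow. Let $\mathcal A$ be the time-zero slice of the region between them. It is invariant under $f^{nq}$. Outside the boxes, the region consists of flow tubes that start from $|E|\le3LK$, with flux $O(\tau\mu LK)$ and duration $\lesssim L$. Inside the boxes it lies in $|H|\le3\mu LK$. Since $m=\delta^2\tau\,dx\wedge dv$,
\begin{equation}\label{area}
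m(\mathcal A)\lesssim m_0K.
\end{equation}

\smallskip
\noindent\emph{Step 2 (Loss in the layer):} The vector field of $\tau H+\mathcal R$ is $\lesssim\tau$ in $C^1$. The change of coordinates, and the iterates $f^j$ with $j\le nq$, distort by at most $\tau^{-C}$. So for $Q\ge\tau^{-10r}$, an orbit in $\mathcal A$ of duration $T$ can be cut into $\lesssim1+\tau T$ blocks of size $\ln Q$. By Lemma \ref{loss}, for $z_0\in\mathcal A\setminus Z_Q$ and $0\le a\le i\le b\le Q/nq$,
\begin{equation}\label{layerloss}
\Delta(a,i,b)\lesssim(1+\tau(b-a))^{1-\beta}\ln Q.
\end{equation}
Also $nq\lambda\lesssim\tau$ on $\mathcal A$.

\smallskip
\noindent\emph{Step 3 (Expansion near the singularity):} Take powers of two $n_0\asymp K^{1/3}$ and $n_1\asymp L^{1/2}$. Start orbits from the band $L/K\le-E\le2L/K$ on one section. For $n_1$ crossings they stay in $L/2K\le-E\le3L/K$ and circle one eye. There the derivative of the return map is
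$$dE'=\Phi_c'\,d\theta+dE,\qquad d\theta'=d\theta+\frac{L}{|E'|}\,dE',\qquad \frac K3\le\frac L{|E'|}\le2K,$$
up to $O(\tau^{10})$. If $|\Phi_c'|\ge K^{-1/2}$, it preserves the cone $|dE|\le K^{-3/4}|d\theta|$ and multiplies $|d\theta|$ by at least $K^{1/3}$.

Divide the crossings into runs of $n_0$. Call a run \emph{good} if $|\Phi_c'|\ge K^{-1/2}$ at each of its crossings. By (G3) and the invariance of flux, a given run fails to be good on a fraction $O(n_0K^{-2/5})=o(1)$ of the band. So on half of the band at least half of the runs are good. Let $Y\subset\mathcal A$ be the set of points whose orbits cross this half during the time interval $[0,L]$. By Lemma \ref{return}(a),(b),
$$m(Y)\gtrsim\delta^2\tau\cdot L\cdot\tau\mu L/K\gtrsim m_0/K.$$

Let $Q_0=\lceil\tau^{-10r}\rceil$ and $z_0\in Y\setminus Z_{Q_0}$. Let $t_0<\dots<t_{n_1}$ be the integer parts of its crossing times. Passing between section coordinates and $M$ distorts by at most $\tau^{-Cr}$. So over a good run
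$$\ell\ge\tfrac13n_0\ln K-O(\ln(1/\tau))\ge n_0.$$
Merge the runs in pairs repeatedly, and use (\ref{layerloss}) at each merger. By (\ref{hier}),
$$\ell(t_0,t_{n_1})\ge\frac{n_1}2-\delta^{-C}\sum_{j\ge0}n_1(2^jn_0)^{-\beta}\ge\frac{n_1}3.$$
Fix an integer $T\approx n_1L$ that exceeds $t_{n_1}$ for all these orbits. Two more uses of (\ref{layerloss}), at $t_0$ and at $t_{n_1}$, give $\ell(0,T)\ge n_1/4$. The set $Z_{Q_0}$ is negligible compared with $Y$. Therefore
\begin{equation}\label{gain}
\Lambda_T:=\frac1T\int_{\mathcal A}\ell(0,T)\,dm\gtrsim\frac{\tau m_0}K.
\end{equation}

\smallskip
\noindent\emph{Step 4 (Infinite time):} Since $\mathcal A$ is invariant,
$$\Lambda_S-\Lambda_{2S}=\frac1{2S}\int_{\mathcal A}\Delta(0,S,2S)\,dm,$$
and $\Lambda_S\to nq\int_{\mathcal A}\lambda\,dm$ as $S\to\infty$. For $S=2^jT$ use (\ref{layerloss}) with $Q=2^jQ_0$, and use the trivial bound $\Delta=O(qS)$ on $Z_Q$. With (\ref{area}),
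$$\Lambda_T-nq\int_{\mathcal A}\lambda\,dm\lesssim\sum_{j\ge0}\Bigl(\tau m_0K(1+j)(2^jn_1)^{-\beta}+\frac1{2^jQ_0}\Bigr)\lesssim\frac{\tau m_0}{K^3}.$$
Here we used $n_1^\beta\asymp K^4$. By (\ref{hier}) this is much smaller than (\ref{gain}). Since $nq\lambda\lesssim\tau$ on $\mathcal A$, the set $\{\lambda>0\}\cap\mathcal A$ has area $\gtrsim m_0/K\ge\delta^{3r^2/2+Cr}$.
\end{proof}

\section{Measure of the set of excluded parameters}\label{measure}

We now estimate the probability that each condition fails. In Sect.~\ref{exG1}--\ref{exG3} we condition on the parameters of the cells of radius at least $\delta$. This fixes $P$, $p/q$ and the coordinates $(x,y)$. These finitely many choices can be made measurably.

\subsection{Dependence on a single cell}\label{single}
For a cell $B$ of radius $\rho$ write $g_\omega=g^+\circ\phi_B\circ g^-$. Step $j$ of an orbit \emph{visits} $B$ if $g^-F(z_{j-1})\in B$. The factors from $\phi_B$ onwards move points by $O(\rho^r)$. So if the center of $B$ is within $\rho/20$ of $z_i$, then step $i$ visits the core of $B$, and no step $j$ with $\dist(z_j,z_i)\ge4\rho$ visits $B$.

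\begin{lemma}\label{jet}
Let $y$ be in the core of $B$. The map sending $\omega_B$ to the $3$-jet of $\phi_B$ at $y$ is a submersion to the manifold of $3$-jets at $y$ of area-preserving maps. The pair $(\phi_B(y),D\phi_B(y))$ lies in a bounded part of $B\times SL(2,\mathbb R)$. Its law has density $O(\rho^{-5r-2})$ with respect to area times Haar measure.
\end{lemma}
\begin{proof}
In the coordinate $u$, $\phi_B$ is the time-one map of $\chi p_t$ with $t=\nu^{-2}\rho^{r-1}\omega_B$. At $t=0$ the derivative of its $3$-jet with respect to $t$ is the $3$-jet of $X_{p_t}$. This is an arbitrary $3$-jet of a Hamiltonian vector field. The parameter $t$ is uniform on a small cube of side at least $\rho^r$, and the $1$-jets form a $5$-dimensional manifold.
\end{proof}

\begin{lemma}\label{ks}
Almost surely, every periodic point of $f$ is hyperbolic or nondegenerate elliptic.
\end{lemma}
\begin{proof}
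A periodic orbit visits some cell $B$ exactly once per period, in its core. Fix $B$, the period and all other parameters. The visit is then a fixed point $y$ of $G\circ\phi_B$, where $G$ does not depend on $\omega_B$. By Lemma \ref{jet}, the pairs $(y,\omega_B)$ with $G\phi_B(y)=y$ form a $15$-dimensional $C^1$ manifold. The map from it to the $3$-jet of $G\circ\phi_B$ at $y$ is a submersion. Among the jets fixing a point, those that are neither hyperbolic nor nondegenerate elliptic form a null set. So the bad pairs are null in this manifold, and their projection to $\omega_B\in\mathbb R^{15}$ is null. There are countably many cells and periods.
\end{proof}

\subsection{Exclusion due to (R)}\label{exR}

\begin{lemma}\label{lemR}
Almost surely, (R)$_Q$ holds for all large $Q$.
\end{lemma}
\begin{proof}
Fix $0<i\le b\le Q$ and a power of two $\rho\le1/Q$. Let $Y$ be the set of $z_0$ such that $\dist(z_i,z_j)\ge4\rho$ for all $j\in(0,b]\setminus\{i\}$, and
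$$\dist(z_0,z_b)<\rho^{6r}\quad\text{or}\quad\Delta(0,i,b)>6r\ln(1/\rho).$$
For $z_0\in Y$ there is a cell $B$ of radius $\rho$ that is visited only at step $i$, and in its core. Fix $B$ and all parameters other than $\omega_B$. Let $\bar f$ be $f$ with the factor $\phi_B$ deleted. Then
$$y=g^-F\bar f^{\,i-1}(z_0),\qquad y'=\phi_B(y),\qquad z_b=\bar f^{\,b-i}g^+(y').$$
The first and last maps preserve area and do not depend on $\omega_B$.

Fix $z_0$ with $y$ in the core. The first alternative confines $y'$ to a set of area $O(\rho^{12r})$. For the second, write $Df^b(z_0)=A_2(y')\,D\phi_B(y)\,A_1$. Here $\|A_1\|\asymp e^{\ell(0,i)}$ and $\|A_2\|\asymp e^{\ell(i,b)}$. We have
$$\|A_2DA_1\|\ge\|A_2\|\,\|A_1\|\,|\langle De_1,e_2\rangle|$$
for unit vectors $e_1,e_2$ that depend only on $A_1,A_2$. So for given $y'$, the second alternative confines $D\phi_B(y)$ to a set of Haar measure $O(\rho^{6r})$.

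By Lemma \ref{jet}, both alternatives have probability $O(\rho^r)$. The points $z_0$ with $y\in B$ have area $m(B)$, and $\sum_Bm(B)=O(1)$. Hence $\mathbb E\,m(Y)=O(\rho^r)$.

A violation in (R)$_Q$ puts $z_a$ in one of these sets, with $4\rho\le s<8\rho$. Summing over $a,i,b,\rho$, the expected area of the violating points is $O(Q^{3-r})$. So (R)$_Q$ fails with probability $O(Q^{4-r})$, and the Borel--Cantelli lemma applies.
\end{proof}

\subsection{Exclusion due to (G1)}\label{exG1}

\begin{lemma}\label{lemG1}
(G1) fails with probability $O(\delta)$.
\end{lemma}
\begin{proof}
We have $\|V_s\|_{C^{30}}\lesssim\delta^{3r}$. Also, for any $x,x'$ there is $s$ with
\begin{equation}\label{separate}
|V_s(x)-V_s(x')|\gtrsim\delta^{3r}\dist(x-x',q^{-1}\mathbb Z).
\end{equation}
To see this, assume $|x-x'|\le1/(2q)$. If $(x,0)$ and $(x',0)$ are within $\rho_1/8$ in $M$, use a linear monomial of a cell of radius $\rho_1$ whose core contains both. Otherwise use the constant monomial of a cell of radius $\rho_1/32$ whose core contains $(x,0)$.

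Let $\kappa=\max_s\|V_s\|_{C^0}$. The function $\Psi=\max_xV(x)$ is convex and $\kappa$-Lipschitz in each $\omega_s\in\mathbb R$. Its second derivative in $\omega_s$ is thus a measure of mass at most $2\kappa$. By the Hardy--Littlewood maximal inequality, outside a set of $\omega_s$ of length $O(\delta^4)$ the derivative $\partial_s\Psi$ exists and
$$\Psi(\omega_s+t)\le\Psi(\omega_s)+t\,\partial_s\Psi+\delta^{-4}\kappa t^2\quad\text{for all }t\in\mathbb R.$$
With probability $1-O(\delta^2)$ this holds for all $s$ at once. If $x_0$ is a maximum point of $V$, then $\partial_s\Psi=V_s(x_0)$. Hence
$$V(x)+tV_s(x)\le V(x_0)+tV_s(x_0)+\delta^{-4}\kappa t^2.$$
Optimizing in $t$ gives $V(x_0)-V(x)\ge\delta^4|V_s(x)-V_s(x_0)|^2/(4\kappa)$. Now use (\ref{separate}).
\end{proof}

\subsection{Exclusion due to (G2)}\label{exG2}

\begin{lemma}\label{lemG2}
The probability that (G1) holds and (G2) fails is $O(\delta)$.
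\end{lemma}
\begin{proof}
There are $O(|\ln\delta|)$ possible values of $\tau$, so we may fix one. For an edge $c$ with time parameter $t$, an integer $l$ and a cutoff $\zeta(x)$, put
$$I_l(c,\zeta)=\int_ce^{2\pi ilt}\zeta\,d\hat\psi.$$
By (\ref{mel}), the Fourier coefficient of $\Phi_c$ of index $-l$ is at most $(\mu\tau^2)^{-1}\sum_{j<q}|I_{-l}(R^jc,1)|$ in modulus. The mean of $\Phi_c$ is zero, because the edges $R^jc$ form a closed curve. So it suffices to show, for all $c$,
\begin{equation}\label{target}
\sum_{l\ne0}l^8|I_l(c,1)|\lesssim\mu\tau^2=\mu_1\tau^{-1/2}.
\end{equation}
The trivial bound for $I_l$ is $\mu_1/\tau$. We must therefore gain a factor $\tau^{1/2}$.

\smallskip
\noindent\emph{Step 1 (High frequencies and slow arcs):} Let $\varsigma=|\dot x|/\sigma\le1$ be the scaled speed on $c$, so that $\int\varsigma\,dt\le1/\tau$. In the variables $(x/\sigma,v)$ we have $\dot\gamma_c=O(\varsigma)$. Differentiate $\ddot\gamma_c=\tau DX_H\,\dot\gamma_c$ repeatedly and use Lemma \ref{nf}(d). This shows that all higher derivatives of $\gamma_c$ are $\lesssim\tau\varsigma$ in these variables.

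Let $j=\lfloor r/2\rfloor-1$, and suppose the scaled derivatives of $\zeta$ are $O(1)$. By (\ref{fine}), the $j$th time derivative of $\zeta\frac d{dt}\hat\psi(\gamma_c)$ is $\lesssim\mu_1\varsigma(\varsigma^j+\tau)$. Integrating by parts $j$ times gives
$$|I_l(c,\zeta)|\lesssim\mu_1\tau^{-1}|l|^{-j}\Bigl(\tau+\sup_{\mathrm{supp}\,\zeta}\varsigma^j\Bigr).$$
Note that $\delta^{2j}\lesssim\delta^r\le\tau^{1/2}$. So the terms of (\ref{target}) with $|l|>\delta^{-2}$ obey the required bound. So does the contribution of the region $\varsigma\le\delta^2$. Since $\varsigma\lesssim\dist(x-x_0,q^{-1}\mathbb Z)$, this region contains a neighborhood of size $\gtrsim1$ of the saddles.

\smallskip
\noindent\emph{Step 2 (The other arcs):} Fix a smooth partition of unity in $x$ subordinate to intervals of length $\delta^{C}$, and a partition of $[-1,1]$ into intervals of length $\delta^C$. The exponent is large but absolute. By Step 1 we need only treat $0<|l|\le\delta^{-2}$ and pieces $\zeta$ at distance $\gtrsim1$ from the saddles.

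For such a piece, (\ref{separate}) gives $s$ with $|V_s(x)-V_s(x_0)|\gtrsim\tau^2$ on $\mathrm{supp}\,\zeta$. Let $\omega_s$ vary over a neighborhood of its interval of the partition, keeping $\tau$ and all other parameters fixed. If the intervals are short enough, this inequality and (G1) persist with slightly worse constants.

On the edge, $\partial_xt=1/(\tau H_v)$. By Lemma \ref{nf}(c),(e),
$$\tfrac12H_v^2=h''(0)\,\tau^{-2}\bigl(V(x_0)-V(x)\bigr)$$
up to an error $\lesssim\delta^r$, also after differentiation in $\omega_s$. Moreover $\partial_s\max V=V_s(x_0)$. Hence $|\partial_s\partial_xt|\approx1/\tau$ on $\mathrm{supp}\,\zeta$, and the next two derivatives in $\omega_s$ are $\lesssim1/\tau$.

Write $I_l=\int e^{2\pi ilt(x)}a(x)\,dx$, where $a=\zeta\frac d{dx}\hat\psi(x,v(x))$. The functions $\psi_1,\psi_2$ do not depend on $\omega_s$. So by (\ref{split}), (\ref{fine}) and Lemma \ref{nf}(e), the function $a$ and its first two derivatives in $\omega_s$ are $\lesssim\mu_1/\tau$.

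Expand $|I_l|^2$ as a double integral in $x,x'$ with phase $2\pi l(t(x)-t(x'))$. Integrate against a smooth cutoff in $\omega_s$, and integrate by parts twice in $\omega_s$. The result is
$$\int|I_l|^2d\omega_s\lesssim\frac{\mu_1^2}{\tau^2}\iint\frac{dx\,dx'}{(1+|x-x'|/\tau)^2}\lesssim\frac{\mu_1^2}\tau.$$

The number of choices of $s$, of the interval, of $\zeta$, of $l$ and of the upper or lower edge is $\lesssim1$. Integrate over the remaining parameters and apply Chebyshev's inequality. Outside an event of probability $\delta^2$, all these $I_l$ are $\lesssim\mu_1\tau^{-1/2}$. This proves (\ref{target}).
\end{proof}

\subsection{Exclusion due to (G3)}\label{exG3}

\begin{lemma}\label{lemG3}
The probability that (G1) holds and (G3) fails is $O(\delta)$.
\end{lemma}
\begin{proof}
The number $\tau$ is determined by the cells of radius at least $\delta^4$. Condition on all cells of radius at least $\delta\sigma$. This fixes $\Theta$ and $H$, and $\Phi_c'(\theta)$ becomes an affine function of the remaining independent uniform parameters.

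Near the minimum of $V$ there is an arc of $c$, of length $\gtrsim1$ and at distance $\gtrsim1$ from the saddles, on which $|\dot x|\asymp\tau$. For each $\theta$ it contains $\gtrsim1/\tau$ of the points $R^j\gamma_c(j/q-\theta)$ occurring in (\ref{mel}). By Lemma \ref{nf}(a), each of these is at distance at least a constant times $\delta\tau$ in $M$ from all other points of that sum. So for a suitable $\rho\asymp\delta\tau$, each lies in the core of a cell of radius $\rho<\delta\sigma$ that contains no other point of the sum. Such a cell enters $\psi$ in (\ref{split}) only through the term $\psi_1$.

In the coordinate $u$ of the cell, the edge has speed $\asymp1$ and acceleration $\lesssim\tau$. Hence one of the monomials $u_1^2,u_2^2$ has second time derivative $\asymp1$. The coefficient of its parameter in $\Phi_c'(\theta)$ has modulus
$$\asymp(\mu\tau^2)^{-1}\delta^{-2}\nu^{-2}\rho^{r+1}\approx\tau^{1/2}.$$
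So $\Phi_c'(\theta)$ has variance $\gtrsim1$. Its law is log-concave, and therefore has density $\lesssim1$. The set in (G3) thus has expected length $\lesssim K^{-1/2}$. So (G3) fails with probability $\lesssim K^{-1/10}$, which is less than $\delta$ by (\ref{hier}).
\end{proof}

We can now finish the proof of the theorem. Fix $n_*$. The $n_*$-regular points of $g_{\omega,\delta}\circ F$ are uniformly separated, by the inverse function theorem, so there are $O(1)$ of them. Apply Lemmas \ref{lemG1}--\ref{lemG3} and the Borel--Cantelli lemma. Almost surely, for every $n_*$ and all small powers of two $\delta$, conditions (G1)--(G3) hold at each of these points.

Take such an $\omega$ for which Lemmas \ref{ks} and \ref{lemR} also hold. Let $P$ be a non-hyperbolic periodic point of $f$. It is nondegenerate elliptic. So for some $n_*$ and all small $\delta$, the map $g_{\omega,\delta}\circ F$ has an $n_*$-regular point within $O(\delta^r)$ of $P$. Lemma \ref{chaos}, with $\delta$ a small constant times the given radius, gives the estimate of the theorem. \qed

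\appendix
\section{Proofs of Lemmas \ref{nf} and \ref{return}}

\subsection{Proof of Lemma \ref{nf}}
Let $\mathcal S^k$ be the class of functions with $\|u\|_{C^j}=O(1+\sigma^{k-j})$ for all $j$. Time-dependent functions are piecewise continuous in $t$, with bounds uniform in $t$. By the tame estimates \cite{Ha}, for $k\ge2$ this class is preserved by products, compositions, flows and nondegenerate implicit functions. Differentiation lowers $k$ by one. Put $\varepsilon^2=\delta^{r-3}$.

\smallskip
\noindent\emph{Step 1 (Suspension):} Rescaling the bounds of Sect.~\ref{setup} gives
$$\tilde f^n=R\circ U\circ\varphi_h^{1/q},\qquad U-\id\in\delta^{r-1}\mathcal S^r.$$
The map $U$ is exact, since $\tilde f^n$ preserves area on a disc. Let $S$ be its generating function, and let $U_t$ be generated by $tS$. The isotopy $U_{qt}\circ\varphi_h^t$, $0\le t\le1/q$, has a Hamiltonian $\mathcal H=h+W$ with $W\in\varepsilon^2\mathcal S^{r-1}$. Extend it by
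\begin{equation}\label{sym}
\mathcal H(z,t+1/q)=\mathcal H(Rz,t).
\end{equation}
Then $\mathcal H$ has period one in $t$. Since $h'(0)=0$, the time average of $W$ on $y=0$ is $\sum_jS(x+j/q,0)$, up to terms quadratic in $S$.

\smallskip
\noindent\emph{Step 2 (One averaging step):} Let $\mathcal H=\mathcal H_0(z)+\mathcal H_1(z,t)$, with both terms satisfying (\ref{sym}). Let $\bar{\mathcal H}_1$ be the time average of $\mathcal H_1$, and let $u$ be the primitive in $t$ of $\mathcal H_1-\bar{\mathcal H}_1$ with mean zero. The change of variables $\varphi^1_{u(\cdot,t)}$ transforms $\mathcal H$ into $\mathcal H_0+\bar{\mathcal H}_1+\mathcal H_2$, where
\begin{equation}\label{lie}
\mathcal H_2=\int_0^1\{\mathcal H_0+s\mathcal H_1+(1-s)\bar{\mathcal H}_1,\,u\}\circ\varphi^s_{u(\cdot,t)}\,ds.
\end{equation}
The function $u$ also satisfies (\ref{sym}). So the symmetry is preserved, and $\bar{\mathcal H}_1$ has period $1/q$ in $x$. The change of variables at $t=0$ conjugates $\tilde f^n$ to $R$ composed with the new flow from time $0$ to time $1/q$.

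\smallskip
\noindent\emph{Step 3 (The potential):} Perform $400$ such steps. All changes of variables lie in $\id+\varepsilon^2\mathcal S^{r-C}$, and all new terms lie in $\varepsilon^2\mathcal S^{r-C}$. On $|y|\le\varepsilon$, use the variables $(x,y/\varepsilon)$ and divide Hamiltonians by $\varepsilon^2$. There $h$ and $W$ are bounded in $C^{r-1}$, and each step (\ref{lie}) gains a factor $\varepsilon$ at the cost of one derivative. So the last time-dependent term is $O(\varepsilon^{402})=O(\tau^{130})$ on $|y|\le\varepsilon/2$. It belongs to $\mathcal S^0$. By interpolation, all its derivatives in $(x,y)/\sigma$ are $O(\tau^{120})$ on that strip.

For each $x$, the autonomous part has a unique minimum point $y_0(x)\in\varepsilon^2\mathcal S^{r-C}$. After the symplectic shift $y\mapsto y-y_0(x)$, that part becomes
$$V^\sigma(x)+\tfrac12a(x,y)y^2,\qquad a=h''(0)+O(|y|+\varepsilon^2).$$
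The function $V^\sigma$ is $O(\varepsilon^2)$ in $C^{r-C}$ and has period $1/q$. Each integration of a derivative over a period gains a factor $1/q$. Hence
$$\|(V^\sigma)'\|_{C^{30}}=O(\varepsilon^2q^{C-r})\lesssim\delta^{3r}.$$

All these operations depend smoothly on $S\in C^{j_0}$, with $j_0$ an absolute constant and with bounds $\lesssim1$. The terms of (\ref{lie}) that are linear in $W$ contain the factor $h'(y)$, which vanishes at $y=0$. Therefore
$$V^\sigma(x)=\sum_jS(x+j/q,0)+\mathcal Q(S),$$
where $\mathcal Q$ vanishes to second order at $S=0$. On the functions that occur, $\mathcal Q$ has Lipschitz constant $\lesssim\delta^r$ from $C^{j_0}$ to $C^{31}$.

Let $V_0$ be the function $V^\sigma$ for $\sigma=\delta^3$ with all $\omega_s=0$. Decreasing $\sigma$ changes $S$ by $\lesssim\delta^{4r}$ in $C^{j_0}$, modulo constants. Turning on the $\omega_s$ adds $\delta^{-2}\sum_{B\in\mathcal B}\psi_B\circ R$, which is $\lesssim\delta^{3r}$, and an error $\lesssim\delta^{4r}$. Hence
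\begin{equation}\label{pot}
\|(V^\sigma-V)'\|_{C^{30}}\lesssim\delta^{4r}.
\end{equation}
The first three derivatives of $S$ in $\omega_s$ lie in $\delta^{3r-C}\mathcal S^{j_0}$. So (\ref{pot}) may be differentiated three times in $\omega_s$, and these derivatives of the changes of variables are $\lesssim\delta^{3r}$.

\smallskip
\noindent\emph{Step 4 (Averaging to high order):} Put $y=\tau v$ and subtract a constant from $V^\sigma$. With respect to $d(x/\sigma)\wedge dv$, the Hamiltonian is $\tau/\sigma$ times
$$\tfrac12av^2+\tau^{-2}V^\sigma+O(\tau^{118}).$$
The first two terms have all scaled derivatives $O(1)$, and the scaled derivatives of their Hessian in $(x,v)$ are $\lesssim1$. For derivatives of $V^\sigma$ of order up to $31$ this follows from Step 3. For higher orders it follows from $V^\sigma\in\mathcal S^{r-C}$ and $\tau^{-2}\le\sigma^{-3}$. The scaled derivatives of the last term are $O(\tau^{118})$.

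Each further step (\ref{lie}) now gains the factor $\tau/\sigma\asymp\tau^{1/r^2}$. After $10r^3$ steps the time-dependent term is $O(\tau^{10r})$. The corrections to the autonomous part and to the coordinates are $O(\tau^{100})$, together with all their scaled derivatives. Three derivatives in $\omega_s$ cost only a factor $\delta^{-C}$.

Let $\tau H$ be the final autonomous part with respect to $dx\wedge dv$, and let $\Theta$ be the total change of variables at $t=0$. Then (a), (b) and (d) follow from the construction. Items (c) and (e) follow from Step 3, in particular from (\ref{pot}). \qed

\subsection{Proof of Lemma \ref{return}}
By (G1), Lemma \ref{nf}(c) and the Morse lemma, there are coordinates $(\xi_1,\xi_2)$ on a neighborhood of size $\gtrsim1$ of a saddle in which
$$H=\xi_1\xi_2,\qquad dx\wedge dv=\Omega\,d\xi_1\wedge d\xi_2,\qquad\Omega\approx1.$$
The change of coordinates, its inverse and $\Omega$ are $\lesssim1$ in $C^{20}$. We use translates of these coordinates at the other saddles. Put $L=\Omega(0)/\tau$. Let the box be $|\xi_1|,|\xi_2|\le\eta$, where $\eta=\tau^{C_1}$ and $C_1$ is a large absolute constant. Orbits enter through $|\xi_2|=\eta$ and leave through $|\xi_1|=\eta$. The flux form on a side is $d(\tau H+\mathcal R)\wedge dt$, which is $(1+o(1))\tau\mu\,dE\wedge d\theta$.

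\smallskip
\noindent\emph{Step 1 (Through a box):} Take $u=\ln|\xi_1|$ as the independent variable. Hamilton's equations become
$$\frac{dt}{du}=\frac{\Omega}{\tau+\partial_2\mathcal R/\xi_1},\qquad\frac{dE}{du}=\frac{\xi_2\partial_2\mathcal R-\xi_1\partial_1\mathcal R}{\mu(\tau+\partial_2\mathcal R/\xi_1)}.$$
Suppose $\tau^3\le|E|\le\tau^{-3}$. In the box we have $\mu|E|/\eta\le|\xi_1|\le\eta$, and $\|\mathcal R\|_{C^{15}}\le\tau^{-C}\mu$. So the right sides are $L+O(\tau^{-C}\eta)$ and $O(\tau^{-C}\eta)$. The same holds for their derivatives in $(t,E)$ up to order ten, because $E\partial_E=\xi_2\partial_2$. The variable $u$ runs over an interval of length $O(|\ln\tau|)$. The passage is therefore
$$(\theta,E)\mapsto\Bigl(\theta+L\ln\frac{\eta^2}{\mu|E|},\ E\Bigr)+O(\tau^{-C}\eta)\quad\text{in }C^8,$$
with $C$ independent of $C_1$. The sign of $E$ decides the exit side.

\smallskip
\noindent\emph{Step 2 (Along an edge):} Between two boxes, use $H$ and the unperturbed time $\int dx/(\tau H_v)$ as coordinates. This change and its inverse are at most $\tau^{-C}$ in $C^{15}$, where $C$ now depends on $C_1$. The unperturbed flow is a translation, and the flight time is $\lesssim L$.

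Hence the perturbed orbit, with its derivatives in $(\theta,E)$, stays within $\tau^{-C}\mu$ of the orbit $\gamma_c(t-\theta)$. The flight time is constant up to $\tau^{-C}\mu$. The increment of $H$ is the sum of the increments $H\circ G-H$ along the unperturbed orbit, up to $\tau^{-C}\mu^2$. To first order these increments are $\mu$ times the terms of (\ref{mel}).

The terms of (\ref{mel}) that lie inside the boxes, and the incomplete unit time intervals at both ends, contribute $O(\tau^{-C}\eta)$ in $C^8$. Here $C$ is again independent of $C_1$, because each term carries a factor $|\dot\gamma_c|$. So the transition is
$$(\theta,E)\mapsto(\theta+\text{const},\ E+\Phi_c(\theta))$$
up to the two errors just described.

Choose $C_1$ so large that the errors $\tau^{-C}\eta$ remain $O(\tau^{10})$ after the two maps are composed. The errors $\tau^{-C}\mu$ are negligible for large $r$. This proves the lemma. \qed

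\end{document}
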